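\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\pn}[1]{\|#1\|_{\mathcal P}}

\title[CLT and Topological Expansion for Convex Multi-Matrix Models]{On the Rate of Convergence in the Central Limit Theorem and the Topological Expansion for Convex Multi-Matrix Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We consider several Hermitian random matrices coupled by a polynomial potential whose trace is uniformly convex, with no smallness assumption on the coupling. Linear statistics are shown to approach the Gaussian law at the optimal rate~$O(1/n)$ in total variation. The free energy and the cumulants of traces of polynomials have complete expansions in powers of~$1/n^2$, and the coefficients are the analytic continuations of the generating functions of colored maps. The main lemma bounds cumulants of growing order. Its proof rests on an operator-norm estimate for the linearized Langevin equation.
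\end{abstract}

\maketitle

\section{Introduction}

This paper establishes the central limit theorem (CLT) with the optimal rate of convergence, together with the complete topological expansion, for ensembles of several interacting Hermitian matrices. The only assumption on the polynomial potential is uniform convexity. In particular, the interaction may be arbitrarily strong.

Fix~$d\ge1$, and let~$\mathcal M$ be the space of $d$-tuples~$X=(X_1,\dots,X_d)$ of Hermitian $n\times n$ matrices. Set
\[
  \langle X,Y\rangle=\sum_i\Tr X_iY_i,\qquad |X|=\langle X,X\rangle^{1/2},\qquad \|X\|=\max_i\|X_i\|,
\]
where~$\|X_i\|$ is the operator norm, and write~$\tr=n^{-1}\Tr$. Let~$\mathcal P_D$ be the space of complex polynomials of degree at most~$D$ in non-commuting self-adjoint variables~$x_1,\dots,x_d$. The sum of the absolute values of the coefficients of~$P$ is denoted by~$\pn P$.

A self-adjoint polynomial~$V$ is called \emph{$c$-convex} if~$\Tr V(X)-\frac c2|X|^2$ is a convex function on~$\mathcal M$ for every~$n$. We say \emph{convex} if~$c=0$ and \emph{uniformly convex} if~$c>0$. A uniformly convex~$V$ defines the probability measure
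\begin{equation}
  \label{measure}
  \mathbb P_n^V(dX)=\frac1{Z_n^V}\,e^{-n\Tr V(X)}\,dX,\qquad X\in\mathcal M.
\end{equation}
The potential~$V_0=\frac12\sum_i x_i^2$ gives independent matrices from the Gaussian unitary ensemble (GUE). Other uniformly convex potentials are
\[
  V_0+\lambda\Big(\sum_i x_i^2\Big)^2,\qquad
  V_0+\lambda\sum_i x_i^4+\theta\sum_{i\sim j}(x_i-x_j)^2,\qquad \lambda,\theta\ge0,
\]
where~$\sim$ is the adjacency relation of any graph on~$\{1,\dots,d\}$. After rescaling, the second family includes the Ising and Potts models on random quartic maps.

Let~$\mathcal N$ be a standard Gaussian variable, and let~$d_{\mathrm{TV}}$ be the total variation distance, which dominates the Kolmogorov--Smirnov distance.

\begin{theorem}
  \label{th_clt}
  Let~$V$ be uniformly convex, let~$P$ be a self-adjoint polynomial, and let~$f\in C^2(\mathbb R)$ be real-valued, with~$f''$ of at most polynomial growth. Set~$S_n=\Tr f(P(X))$. Then, under~\eqref{measure}, the limit~$\sigma^2=\lim_n\Var S_n$ exists, and if~$\sigma>0$, then
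  \begin{equation}
    \label{eq_clt}
    \limsup_{n\to\infty}\ n\,d_{\mathrm{TV}}\bigg(\frac{S_n-\E S_n}{\sqrt{\Var S_n}},\,\mathcal N\bigg)<+\infty.
  \end{equation}
  If~$f$ is a polynomial, then~$\varkappa=\lim_n n^{-1}\E S_n$ exists, and~\eqref{eq_clt} also holds for~$(S_n-n\varkappa)/\sigma$.
\end{theorem}

\begin{remark}
  The rate cannot be improved. For GUE, $\Tr X^2$ is a multiple of a chi-square variable with~$n^2$ degrees of freedom, and after normalization its Kolmogorov--Smirnov distance from~$\mathcal N$ is of exact order~$1/n$. Convexity cannot simply be dropped either: the CLT fails for multi-cut potentials already when~$d=1$ (see~\cite{Pastur}).
\end{remark}

The second theorem describes all corrections to the Gaussian law. For a list of polynomials~$\mathbf P=(P_1,\dots,P_k)$, define the normalized joint cumulant under~\eqref{measure},
\[
  K_n^V[\mathbf P]=n^{k-2}\operatorname{Cum}\big(\Tr P_1(X),\dots,\Tr P_k(X)\big).
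\]
For GUE, Wick's formula gives the finite sum (see~\cite{BIPZ,GMS1})
\begin{equation}
  \label{wick}
  K_n^{V_0}[\mathbf P]=\sum_{g\ge0}n^{-2g}M_g[\mathbf P].
\end{equation}
Here~$M_g$ is multilinear. If the~$P_i$ are monomials, regarded as labeled vertices with cyclically ordered colored half-edges, then~$M_g[\mathbf P]$ counts the color-preserving gluings that produce a connected map of genus~$g$.

Fix an even~$D\ge2$, and let~$c\in(0,1]$ and~$A\ge d/2$. Denote by~$\mathcal V$ the set of $c$-convex~$V\in\mathcal P_D$ with~$\pn V\le A$. This set is convex and contains~$V_0$, and each uniformly convex polynomial lies in a set of this form. We write~$W^{(j)}$ for the list made of~$j$ copies of~$W$.

\begin{theorem}
  \label{th_exp}
  There are multilinear forms~$F_g^V$ on~$\mathcal P_D$, where~$g\ge0$ and~$V\in\mathcal V$, with the following properties.
  \begin{enumerate}[label=\textnormal{(\roman*)}]
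  \item For every~$\mathbf P$ and every~$G\ge1$, uniformly in~$V\in\mathcal V$,
    \[
      K_n^V[\mathbf P]=\sum_{g<G}n^{-2g}F_g^V[\mathbf P]+O(n^{-2G}).
    \]
  \item There is~$r>0$, depending only on~$d,D,c,A$, such that the series
    \[
      \sum_{j\ge0}\frac{(-1)^j}{j!}F_g^V[\mathbf P,W^{(j)}]
    \]
    converges absolutely for all~$W\in\mathcal P_D$ with~$\pn W<r$. If~$V+W\in\mathcal V$, then its sum is~$F_g^{V+W}[\mathbf P]$.
  \item With~$V_t=V_0+t(V-V_0)$, for every~$G\ge1$,
    \[
      \log\frac{Z_n^V}{Z_n^{V_0}}=-\sum_{g<G}n^{2-2g}\int_0^1F_g^{V_t}[V-V_0]\,dt+O(n^{2-2G}).
    \]
  \end{enumerate}
\end{theorem}

For a single matrix, the CLT goes back to Johansson~\cite{Johansson}. Berezin and Bufetov~\cite{BB} bounded the Kolmogorov--Smirnov distance by~$O(n^{-1/5})$ for the Gaussian and Laguerre ensembles and by~$O(n^{-1/3})$ for the Jacobi ensemble, and they asked for rate-optimal estimates. Their question is the starting point of this work, although ensembles with hard edges are not treated here. For polynomial statistics of GUE, the rate~$1/n$ in the Kantorovich distance is due to Lambert, Ledoux, and Webb~\cite{LLW}. Angst, Herry, Malicet, and Poly~\cite{AHMP} obtained it in total variation for one-cut $\beta$-ensembles. The one-matrix topological expansion was proved in~\cite{APS,EM,BG}. These works use the joint density of the eigenvalues, which has no counterpart for a general potential in~$d\ge2$ variables.

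For several matrices, the expansion was predicted by 't~Hooft~\cite{tHooft} and by Br\'ezin, Itzykson, Parisi, and Zuber~\cite{BIPZ}. It is known when~$V$ is sufficiently close to~$V_0$. In that regime Guionnet and Maurel-Segala~\cite{GMS1,GMS2} proved the planar limit, the CLT, and the first correction, and Maurel-Segala~\cite{MS} obtained all orders; see also Parraud and Schnelli~\cite{PS}. Away from~$V_0$, and apart from solvable models, the available results concern the leading order. Guionnet and Shlyakhtenko~\cite{GS} proved convergence and analyticity of the planar limit under a notion of convexity given by an operator inequality, which is stronger than convexity of the trace. Jekel~\cite{Jekel} proved convergence for uniformly convex potentials with bounded Hessian. To our knowledge, neither the CLT, nor the expansion, nor analyticity was known for general uniformly convex potentials.

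Theorem~\ref{th_exp} is derived from the following main lemma. It takes the place of the estimate for the characteristic function on a growing interval in~\cite{BB}.

\begin{lemma}
  \label{lem_main}
  There is~$C_*\ge1$, depending only on~$d,D,c,A$, such that
  \[
    \big|K_n^V[P_1,\dots,P_k]\big|\le C_*^k\,k!\,\prod_{i=1}^k\pn{P_i}
  \]
  for all~$V\in\mathcal V$, all~$P_1,\dots,P_k\in\mathcal P_D$, and all~$n\ge k^3$.
\end{lemma}

By~\eqref{wick}, $F_g^{V_0}=M_g$. Part~(ii) of Theorem~\ref{th_exp} therefore identifies the coefficients and shows that none of them has a phase transition in the uniformly convex region.

\begin{corollary}
  Let~$V$ be uniformly convex. The generating functions of maps
  \[
    \sum_{j\ge0}\frac{(-t)^j}{j!}M_g[\mathbf P,(V-V_0)^{(j)}],\qquad g\ge0,
  \]
  continue analytically to a complex neighborhood of~$[0,1]$ that does not depend on~$g$. On~$[0,1]$ their continuations equal~$F_g^{V_t}[\mathbf P]$.
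\end{corollary}

\section{Outline of proof and discussion}

We realize~\eqref{measure} as the stationary law of the Langevin equation, as in~\cite{GS,Jekel}. Cumulants are derivatives with respect to the potential. The corresponding derivatives of the solution satisfy linear equations of the form
\[
  \dot\xi_t+H(X_t)\xi_t=\eta_t,
\]
where~$H$ is the Hessian of~$\Tr V$ and~$\eta$ is a polynomial in the lower derivatives. Convexity bounds~$\xi$ by~$\eta$ in the Hilbert--Schmidt norm. This is not enough to iterate, because the normalized Hilbert--Schmidt norm does not control products. A bound in the operator norm is needed, and in that norm the linearized flow is not known to contract unless the coupling is small.

The new step is Lemma~\ref{lem_lin}, which gives the operator-norm bound for the sources that actually occur. Its proof splits the driving noise at a time~$-T$. The noise before~$-T$ has little influence on~$\xi_0$ in the Hilbert--Schmidt sense, and Gaussian concentration turns this into a statement about the operator norm. So~$\xi_0$ is close to its conditional expectation given the noise on~$[-T,0]$. In that conditional expectation the matrix~$\xi_{-T}$ is averaged over unitary conjugations. Up to a small error, it then enters only through normalized traces, and these are controlled by the Hilbert--Schmidt bound. The outcome is an inequality of the form~$\|\xi\|\le\frac12\|\xi\|+C\|\eta\|$, similar in shape to the Doeblin--Fortet inequality for transfer operators.

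In Section~\ref{sec_main} we iterate this bound and obtain Lemma~\ref{lem_main}. In Section~\ref{sec_exp} we join~$V_0$ to~$V$ by a finite chain of small deformations. At~$V_0$ the cumulants are polynomials in~$n^{-2}$. Lemma~\ref{lem_main} allows us to carry along the chain the weaker property of being exponentially well approximated by such polynomials. Markov's inequality converts this property into an asymptotic expansion. That last device is the polynomial method of Chen, Garza-Vargas, Tropp, and van Handel~\cite{CGTV,CGV}; for its application to cumulants of smooth statistics of independent Gaussian matrices, see Collins and Nagatsu~\cite{CN}.

Theorem~\ref{th_clt} is proved in Section~\ref{sec_clt} by Stein's method, in the manner of Chatterjee~\cite{Chatterjee} and Nourdin and Peccati~\cite{NP}. The Stein kernel comes from the covariance representation of Helffer and Sj\"ostrand~\cite{HS}, and its variance is bounded by Lemma~\ref{lem_lin}.

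We make no claim about the convergence of the series in~$g$, and we have not tried to optimize the constants or the condition~$n\ge k^3$.

\section{Analysis of the Langevin equation}
\label{sec_lang}

Let~$V\in\mathcal V$ and~$n\ge2$. Constants denoted by~$C$ may change from line to line and depend only on~$d,D,c,A$; any further dependence is shown by subscripts. For a random scalar, matrix, or tuple~$\xi$, we write~$\|\xi\|_q=(\E\|\xi\|^q)^{1/q}$. For a single matrix, $|\cdot|$ is the Hilbert--Schmidt norm.

\subsection{The stationary solution}
Let~$\nabla V(X)\in\mathcal M$ be the gradient of~$\Tr V$, and let~$H(X)$ be its Hessian. The components of~$\nabla V$ are polynomials. Each component of~$H(X)Y$ is a linear combination of terms~$a(X)Y_jb(X)$, where~$a$ and~$b$ are monomials. By assumption, $\langle H(X)Y,Y\rangle\ge c|Y|^2$.

Let~$(B_t)_{t\in\mathbb R}$ be a Brownian motion in~$\mathcal M$ with variance~$2/n$ per unit time in each orthonormal direction. The measure~\eqref{measure} is reversible for the equation
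\begin{equation}
  \label{sde}
  dX_t=-\nabla V(X_t)\,dt+dB_t.
\end{equation}
If~$X$ solves~\eqref{sde} and~$\tilde X$ solves the same equation with an additional drift~$\rho_t$, then convexity gives
\begin{equation}
  \label{contr}
  |X_t-\tilde X_t|\le e^{-c(t-u)}|X_u-\tilde X_u|+\int_u^te^{-c(t-v)}|\rho_v|\,dv,\qquad u\le t.
\end{equation}
Hence the solutions started from zero at time~$u$ converge, as~$u\to-\infty$, to a stationary solution. From now on~$X_t$ is this solution. Its law is~\eqref{measure}.

By a \emph{functional} we mean a function~$\xi$ of the increments of~$B$ on~$(-\infty,0]$. Evaluating it on the path shifted by~$t$ gives a stationary process~$\xi_t$ with~$\xi_0=\xi$. A functional is \emph{equivariant} if~$\xi(UBU^*)=U\xi(B)U^*$ for every unitary~$U$. The functional~$X=X_0$ is equivariant.

For~$h\in L^2(\mathbb R;\mathcal M)$, let~$\partial_h$ be the Malliavin derivative corresponding to the shift~$dB_t\mapsto dB_t+\varepsilon h_t\,dt$, and let~$\mathbb D^{1,q}$ be the usual Sobolev space~\cite{NP}. For~$T\ge0$ set
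\[
  L_T(\xi)=\sup\big\{|\partial_h\xi|:\ \|h\|_{L^2}\le1,\ \operatorname{supp}h\subset(-\infty,-T]\big\},\qquad L=L_0.
\]
By~\eqref{contr}, $X_u$ is Lipschitz along such shifts, and
\begin{equation}
  \label{lipX}
  L_T(X_u)\le(2c)^{-1/2}\min\{1,e^{-c(u+T)}\},\qquad u\le0.
\end{equation}
Let~$\mathcal F_T$ be the $\sigma$-field generated by the increments of~$B$ on~$[-T,0]$; thus~$\mathcal F_0$ is trivial.

\begin{lemma}
  \label{lem_conc}
  If~$2\le q\le n$ and~$\xi\in\mathbb D^{1,q}$ is an $\mathcal M$-valued functional, then
  \[
    \big\|\xi-\E[\xi\mid\mathcal F_T]\big\|_q\le C\|L_T(\xi)\|_q.
  \]
\end{lemma}

\begin{proof}
  The Maurey--Pisier inequality~\cite[Theorem~2.2]{Pisier} states that a smooth function~$\xi$ of a centered Gaussian vector~$\gamma$, with values in a normed space, satisfies~$\|\xi(\gamma)-\E\xi(\gamma)\|_q\le\frac\pi2\|\xi'(\gamma)\gamma'\|_q$, where~$\gamma'$ is an independent copy of~$\gamma$. By density it extends to~$\mathbb D^{1,q}$. Apply it to the noise before time~$-T$, conditionally on~$\mathcal F_T$.

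  Given~$B$, the tuple~$Y=\xi'(\gamma)\gamma'$ is centered Gaussian. For unit vectors~$v,w\in\mathbb C^n$, the real and imaginary parts of~$v^*Y_iw$ have variance at most~$2L_T(\xi)^2/n$. So the conditional $L^n$ norm of~$v^*Y_iw$ is at most~$CL_T(\xi)$. Next, $\|Y\|\le2\max|v^*Y_iw|$, where~$i\le d$ and~$v,w$ run over a $1/4$-net of the unit sphere with at most~$9^{2n}$ points. The conditional $L^n$ norm of~$\|Y\|$ is therefore at most~$2(d\,9^{4n})^{1/n}CL_T(\xi)$. Since~$q\le n$, the lemma follows.
\end{proof}

Integration by parts in~\eqref{measure} gives~$\E\langle\nabla V(X),X\rangle=dn$. Convexity and the bound~$|\nabla V(0)|\le C\sqrt n$ then give~$\E|X|^2\le Cn$. The matrices~$\E X_i$ are scalar by invariance, so~$\|\E X\|\le C$. By Lemma~\ref{lem_conc} with~$T=0$ and~\eqref{lipX}, there is a constant~$R$ such that
\begin{equation}
  \label{apriori}
  \|X\|_n\le C,\qquad \mathbb P\{\|X\|>R-1\}\le e^{-n}.
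\end{equation}

\subsection{The linearized equation}
Choose a smooth function~$\phi:\mathbb R\to[-2R,2R]$ with~$|\phi'|\le1$ and~$\phi(x)=x$ on~$[-R,R]$. Set~$\hat X=(\phi(X_1),\dots,\phi(X_d))$. The functional calculus of~$\phi$ is $1$-Lipschitz in the Hilbert--Schmidt norm, so~\eqref{lipX} holds for~$\hat X$ as well.

Let~$J_{u,t}$ be the propagator of the equation~$\dot\xi=-H(\hat X_t)\xi$ from time~$u$ to time~$t\ge u$. The Hessian is bounded below at every point of~$\mathcal M$, and~$\|\hat X\|\le2R$. Hence
\begin{equation}
  \label{prop}
  |J_{u,t}Y|\le e^{-c(t-u)}|Y|,\qquad \|J_{u,t}Y\|\le e^{C(t-u)}\|Y\|.
\end{equation}
The stationary solution of~$\dot\xi_t+H(\hat X_t)\xi_t=\eta_t$ is given by the functional
\[
  \mathcal J\eta=\int_{-\infty}^0J_{u,0}\eta_u\,du.
\]

Let~$\mathcal B_q$ be the space of equivariant matrix-valued or $\mathcal M$-valued functionals in~$\mathbb D^{1,q}$, with the norm
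\[
  [\xi]_q=\big\|\,\|\xi\|+L(\xi)\,\big\|_q.
\]
For matrix-valued functionals, the Leibniz rule and H\"older's inequality give
\begin{equation}
  \label{alg}
  [\xi\eta]_q\le[\xi]_{q_1}[\eta]_{q_2},\qquad 1/q\ge1/q_1+1/q_2.
\end{equation}
Since~$\|\hat X\|+L(\hat X)\le C$ almost surely, multiplication by a component of~$\hat X$ changes~$[\,\cdot\,]_q$ by at most a constant factor.

\begin{lemma}
  \label{lem_lin}
  There are constants~$C$ and~$n_0$ such that, for~$n\ge n_0$, $2\le q\le\sqrt n$, and every $\mathcal M$-valued~$\eta\in\mathcal B_q$,
  \[
    [\mathcal J\eta]_q\le C[\eta]_q.
  \]
\end{lemma}

The proof takes up the rest of the section. Put~$\xi=\mathcal J\eta$. This functional is equivariant, and the first bound in~\eqref{prop} gives
\begin{equation}
  \label{hs}
  \big\|\,|\xi|\,\big\|_q\le C\sqrt n\,[\eta]_q.
\end{equation}
In particular, $\|\xi\|_q$ is finite.

\subsection{First step: the remote past}
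The coefficients of the linearized equation are bounded and Lipschitz in the noise, and~$J_{u,0}$ decays exponentially. So~$\xi\in\mathbb D^{1,q}$, and differentiating the equation gives
\[
  \partial_h\xi=\int_{-\infty}^0J_{u,0}\Big(\partial_h\eta_u-H'(\hat X_u)[\partial_h\hat X_u]\,\xi_u\Big)\,du.
\]
Each term of~$H'(\hat X)[Y]\xi$ is a word with one factor from~$Y$, one from~$\xi$, and the others from~$\hat X$. Its Hilbert--Schmidt norm is at most~$C|Y|\,\|\xi\|$. Therefore
\[
  L_T(\xi)\le\int_{-\infty}^0e^{cu}\big(L(\eta_u)+CL_T(\hat X_u)\|\xi_u\|\big)\,du.
\]
By~\eqref{lipX}, stationarity, and Minkowski's inequality,
\begin{equation}
  \label{remote}
  \|L_T(\xi)\|_q\le C[\eta]_q+C(1+T)e^{-cT}\|\xi\|_q,\qquad T\ge0.
\end{equation}

\subsection{Second step: the recent past}
We need an estimate for unitary averages.

\begin{lemma}
  \label{lem_haar}
  Let~$U$ be a Haar unitary matrix of size~$n\ge p$, and let~$A_0,\dots,A_p$ and~$Z_1,\dots,Z_p$ be deterministic matrices. Then, for each~$j\le p$,
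  \[
    \big\|\E\,A_0(UZ_1U^*)A_1\cdots(UZ_pU^*)A_p\big\|\le C_p\,\frac{|Z_j|}{\sqrt n}\prod_{i\ne j}\|Z_i\|\prod_i\|A_i\|.
  \]
\end{lemma}

\begin{proof}
  For a permutation~$\pi$ of~$p$ elements, let~$\Pi_\pi$ be its action on~$(\mathbb C^n)^{\otimes p}$, and let~$|\pi|$ be~$p$ minus the number of its cycles. The Weingarten formula~\cite{CS} reads
  \[
    \E\bigotimes_iUZ_iU^*=\sum_\sigma w_\sigma\Pi_\sigma,\qquad
    w_\sigma=\sum_\pi\mathrm{Wg}(\sigma\pi^{-1})\Tr\Big(\Pi_\pi^{-1}\bigotimes_iZ_i\Big),
  \]
  where~$|\mathrm{Wg}(\pi)|\le C_pn^{-p-|\pi|}$. Put~$z=n^{-1/2}|Z_j|\prod_{i\ne j}\|Z_i\|$. The last trace factorizes over the cycles of~$\pi$, so its modulus is at most~$n^{p-|\pi|}z$. Since~$|\sigma\pi^{-1}|+|\pi|\ge|\sigma|$, we get~$|w_\sigma|\le C_pn^{-|\sigma|}z$.

  Inserting~$\Pi_\sigma$ between the matrices~$A_i$ produces a product of some of them, multiplied by traces of products of the others. For the identity permutation there are no traces, and each transposition changes their number by at most one. So there are at most~$|\sigma|$ traces, and the result has norm at most~$n^{|\sigma|}\prod_i\|A_i\|$.
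\end{proof}

\begin{lemma}
  \label{lem_recent}
  Let~$T,\varepsilon>0$. If~$n\ge n_0(T,\varepsilon)$ and~$2\le q\le\sqrt n$, then every $\mathcal M$-valued~$\xi\in\mathcal B_q$ satisfies
  \[
    \big\|\E[J_{-T,0}\,\xi_{-T}\mid\mathcal F_T]\big\|_q\le\varepsilon\|\xi\|_q+C_{T,\varepsilon}\,n^{-1/2}\,\E|\xi|.
  \]
\end{lemma}

\begin{proof}
  Take a large integer~$m$, and set~$\delta=T/m$, $t_j=-T+j\delta$, and $\Delta_j=B_{t_{j+1}}-B_{t_j}$. Define the Euler approximations
  \begin{gather*}
    Y_0=\hat X_{-T},\qquad Y_{j+1}=Y_j-\delta\nabla V(Y_j)+\Delta_j,\\
    \bar J=(1-\delta H(Y_{m-1}))\cdots(1-\delta H(Y_0)).
  \end{gather*}
  Let~$\mathcal E$ be the norm of~$J_{-T,0}-\bar J$ as an operator on~$(\mathcal M,\|\cdot\|)$, and put~$\Lambda=1+\max_j\|\Delta_j\|$.

  We first show that~$\|\mathcal E\|_q\le\varepsilon$ for a suitable~$m$. Lemma~\ref{lem_conc} gives~$\|\Delta_j\|_n\le C\sqrt\delta$. By Doob's inequality and~\eqref{apriori}, outside an event of probability at most~$Cme^{-n}$ we have, for all~$j$,
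  \[
    \|X_{t_j}\|\le R-1,\qquad \sup_{t_j\le u\le t_{j+1}}\|B_u-B_{t_j}\|\le C\sqrt\delta.
  \]
  Suppose that these bounds hold and that~$\delta$ is small. As long as~$\|X_u\|\le R$, equation~\eqref{sde} gives~$\|X_u-X_{t_j}\|\le C\sqrt\delta<1$ for~$u\in[t_j,t_{j+1}]$. Hence~$\|X_u\|\le R$ and~$\hat X_u=X_u$ on all of~$[-T,0]$. It follows that, in the respective norms,
  \begin{align*}
    X_{t_{j+1}}&=X_{t_j}-\delta\nabla V(X_{t_j})+\Delta_j+O(\delta^{3/2}),\\
    J_{t_j,t_{j+1}}&=1-\delta H(X_{t_j})+O(\delta^{3/2}).
  \end{align*}
  Polynomials are Lipschitz on bounded sets for the operator norm. The discrete Gr\"onwall inequality thus gives~$\|X_{t_j}-Y_j\|\le C_T\sqrt\delta$, and then~$\mathcal E\le C_T\sqrt\delta$. Fix~$m$ so that this is at most~$\varepsilon/2$.

  On the exceptional event we use the bound~$\mathcal E\le C_{T,m}\Lambda^p$, which always holds for some~$p=p(m,D)$. If~$2p\sqrt n\le n$, then by the Cauchy--Schwarz inequality this event contributes at most~$C_{T,m}e^{-\sqrt n/2}$ to~$\|\mathcal E\|_q$. So~$\|\mathcal E\|_q\le\varepsilon$ for large~$n$.

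  The pair~$(Y_0,\xi_{-T})$ is independent of~$\mathcal F_T$. By the conditional Cauchy--Schwarz inequality,
  \[
    \big\|\E[(J_{-T,0}-\bar J)\xi_{-T}\mid\mathcal F_T]\big\|_q
    \le\big\|\E[\mathcal E^2\mid\mathcal F_T]^{1/2}\big\|_q\,\|\xi\|_2\le\varepsilon\|\xi\|_q.
  \]
  It remains to treat~$\bar J\xi_{-T}$. Its components are linear combinations of words in the components of~$Y_0$, $\xi_{-T}$, and the~$\Delta_j$. The lengths and the coefficients are bounded independently of~$n$, and each word contains exactly one factor from~$\xi_{-T}$. By equivariance, the law of~$(Y_0,\xi_{-T})$ is invariant under simultaneous unitary conjugation. We may therefore conjugate this pair by an independent Haar unitary without changing the conditional expectation. Lemma~\ref{lem_haar} and the bound~$\|Y_0\|\le2R$ give
  \[
    \big\|\E[\bar J\xi_{-T}\mid\mathcal F_T]\big\|\le C_{T,m}\Lambda^p\,n^{-1/2}\,\E|\xi|.
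  \]
  Since~$\|\Lambda^p\|_q\le C_{T,m}$, the lemma is proved.
\end{proof}

\subsection{Final step: closing the estimate}
We return to~$\xi=\mathcal J\eta$ and write
\[
  \xi=J_{-T,0}\,\xi_{-T}+\int_{-T}^0J_{u,0}\eta_u\,du.
\]
By the second bound in~\eqref{prop}, the integral has norm at most~$C_T[\eta]_q$. Lemma~\ref{lem_recent} with~$\varepsilon=1/4$ and~\eqref{hs} then give
\[
  \big\|\E[\xi\mid\mathcal F_T]\big\|_q\le\tfrac14\|\xi\|_q+C_T[\eta]_q.
\]
On the other hand, Lemma~\ref{lem_conc} and~\eqref{remote} give
\[
  \big\|\xi-\E[\xi\mid\mathcal F_T]\big\|_q\le C(1+T)e^{-cT}\|\xi\|_q+C[\eta]_q,
\]
where~$C$ does not depend on~$T$. Fix~$T$ so that~$C(1+T)e^{-cT}\le1/4$, and add the two inequalities. As~$\|\xi\|_q$ is finite, we obtain~$\|\xi\|_q\le C[\eta]_q$. Finally, \eqref{remote} with~$T=0$ yields~$\|L(\xi)\|_q\le C[\eta]_q$. This proves Lemma~\ref{lem_lin}.

\section{Proof of Lemma~\ref{lem_main}}
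\label{sec_main}

For fixed~$n$, all moments of~$|X|$ are bounded uniformly in~$V\in\mathcal V$, by~\eqref{lipX} and Gaussian concentration. So we may assume that~$n$ is large. The case of one polynomial follows from~\eqref{apriori}. We will use the differential identity
\begin{equation}
  \label{diff}
  \frac d{ds}K_n^{V+sW}[\mathbf P]=-K_n^{V+sW}[\mathbf P,W],
\end{equation}
which holds along any segment of uniformly convex potentials, with one-sided derivatives at the endpoints.

\subsection{Reduction to convex directions}
It suffices to prove that
\begin{equation}
  \label{reduced}
  \big|K_n^V[Q,P^{(k)}]\big|\le C^{k+1}k!,\qquad 1\le k\le n^{1/3},
\end{equation}
for~$P,Q\in\mathcal P_D$ with~$\pn P,\pn Q\le1$ and~$P$ convex.

Indeed, let~$P_1,\dots,P_k$ be convex with~$\pn{P_i}\le1$. For~$I\subset\{1,\dots,k\}$, the sum~$P_I=\sum_{i\in I}P_i$ is convex and has norm at most~$k$. The polarization formula
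\[
  K_n^V[Q,P_1,\dots,P_k]=\frac1{k!}\sum_I(-1)^{k-|I|}K_n^V[Q,P_I^{(k)}]
\]
extends~\eqref{reduced} to distinct convex polynomials, with~$C$ replaced by~$2eC$.

Next, any monomial in~$\mathcal P_D$ can be written as~$w=y_1\cdots y_D$, where $y_j\in\{1,x_1,\dots,x_d\}$. For~$z$ in the torus~$\mathbb T^D$, consider the self-adjoint matrix
\[
  \Theta_z=\sum_{j=1}^D(z_jE_{j,j+1}+\bar z_jE_{j+1,j})\otimes y_j,
\]
where~$E_{j,l}$ are the $D\times D$ matrix units and the indices are taken modulo~$D$. Let~$P_z$ be the sum of the diagonal entries of~$\Theta_z^D$. Then~$\pn{P_z}\le C$. Moreover, $P_z$ is convex, because~$D$ is even and~$\Tr P_z(X)$ is the $D$th power of a Schatten norm of an affine function of~$X$. Extracting the coefficient of~$z_1\cdots z_D$ gives
\[
  \Tr w(X)=\frac1D\int_{\mathbb T^D}\bar z_1\cdots\bar z_D\,\Tr P_z(X)\,dz,
\]
where~$dz$ is the normalized Haar measure. By multilinearity, the estimate extends to all of~$\mathcal P_D$.

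\subsection{Deformation of the stationary solution}
Fix~$P$, $Q$, and~$k$ as in~\eqref{reduced}, and assume that~$n^{1/6}\ge8D$. For~$s\in[0,1]$, the potential~$V+sP$ is $c$-convex and has norm at most~$A+1$. Let~$X^s$ be the corresponding stationary solution driven by~$B$, and put
\[
  \psi(s)=\E\tr Q(X^s)=K_n^{V+sP}[Q].
\]
By~\eqref{diff}, we have to bound~$\psi^{(k)}(0)$.

We approximate~$X^s-X$ by a polynomial~$\xi(s)=\sum_{j=1}^ks^j\xi^j$ with coefficients in the spaces~$\mathcal B_q$. Set
\[
  N(s,\xi)=\nabla V(\hat X+\xi)-\nabla V(\hat X)-H(\hat X)\xi+s\nabla P(\hat X+\xi),
\]
and let~$N^j$, $1\le j\le Dk$, be the coefficient of~$s^j$ in~$N(s,\xi(s))$. Every word in~$N(s,\xi)$ contains either the factor~$s$ or at least two factors from~$\xi$. So~$N^j$ involves only the~$\xi^i$ with~$i<j$, and we can define recursively
\[
  \xi^j=-\mathcal JN^j,\qquad j=1,\dots,k.
\]

We measure a coefficient of order~$j$ with the exponent~$q_j=\sqrt n/j$. Then~$1/q_j$ is additive in~$j$, and~$8\le q_j\le\sqrt n$ for~$j\le Dk$. Let~$a(s)=\sum_{j\ge1}a_js^j$ be the power series solution of
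\[
  a=C_1(s+a^2)(1+a)^D,\qquad a(0)=0.
\]
Its coefficients are non-negative, and~$a_j\le C^j$ by the implicit function theorem. If the constant~$C_1$ is large enough, then~\eqref{alg}, Lemma~\ref{lem_lin}, and induction on~$j$ give
\begin{equation}
  \label{major}
  [N^j]_{q_j}\le a_j\quad(j\le Dk),\qquad [\xi^j]_{q_j}\le a_j\quad(j\le k).
\end{equation}
Consequently, there is a constant~$s_0>0$ such that, for~$0\le s\le s_0$, the tuple~$\xi(s)$ and the remainder~$\rho(s)=\sum_{j>k}s^jN^j$ satisfy
\[
  \|\xi(s)\|_{8D}\le1,\qquad \|\rho(s)\|_2\le(Cs)^{k+1}.
\]

By construction, the stationary process~$\xi=\xi(s)$ solves
\[
  \dot\xi=-\nabla(V+sP)(\hat X+\xi)+\nabla V(\hat X)+\rho(s).
\]
Thus~$\tilde X=X+\xi$ solves the Langevin equation for~$V+sP$ with the additional drift
\[
  \tilde\rho=\rho(s)+\nabla(V+sP)(X+\xi)-\nabla(V+sP)(\hat X+\xi)-\nabla V(X)+\nabla V(\hat X).
\]
The difference~$\tilde\rho-\rho(s)$ vanishes when~$\|X\|\le R$, and its norm is always at most~$C(1+\|X\|+\|\xi\|)^D$. By~\eqref{apriori} and H\"older's inequality,
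\[
  \|\tilde\rho\|_2\le(Cs)^{k+1}+Ce^{-n/4}.
\]
Apply~\eqref{contr} to~$X^s$ and~$\tilde X$, take $L^2$ norms, and let the initial time tend to~$-\infty$. This gives~$\big\|\,|X^s-\tilde X|\,\big\|_2\le C\sqrt n\,\|\tilde\rho\|_2$. Also,
\[
  |\tr Q(X^s)-\tr Q(\tilde X)|\le C(1+\|X^s\|+\|\tilde X\|)^D\,n^{-1/2}|X^s-\tilde X|.
\]
Replacing~$\tilde X$ by~$\hat X+\xi(s)$ in~$\E\tr Q(\tilde X)$ costs at most~$Ce^{-n/4}$. Finally, $\E\tr Q(\hat X+\xi(s))$ is a polynomial~$\sum_{j\le Dk}b_js^j$, and~$|b_j|\le C^{j+1}$ by~\eqref{major}. Altogether,
\begin{equation}
  \label{approx}
  \Big|\psi(s)-\sum_{j\le k}b_js^j\Big|\le(Cs)^{k+1}+Ce^{-n/4},\qquad 0\le s\le s_0,
\end{equation}
after decreasing~$s_0$ if necessary.

\subsection{Recovering the derivative}
The moment-cumulant formula and~\eqref{apriori}, applied to~$V+sP$, give the crude bound~$|\psi^{(k+1)}(s)|\le n^{Ck}$ on~$[0,1]$. Take the $k$th finite difference at zero with step~$\tau=e^{-\sqrt n}$, and divide it by~$\tau^k$. Applied to~$\psi$, this operation gives an average of~$\psi^{(k)}$ over~$[0,k\tau]$. Applied to the polynomial in~\eqref{approx}, it gives~$k!\,b_k$. Hence
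\[
  |\psi^{(k)}(0)-k!\,b_k|\le kn^{Ck}\tau+2^k(Ck)^{k+1}\tau+C2^k\tau^{-k}e^{-n/4}.
\]
For~$k\le n^{1/3}$ and large~$n$, the right-hand side is less than one. This proves~\eqref{reduced} and Lemma~\ref{lem_main}.

\section{Proof of Theorem~\ref{th_exp}}
\label{sec_exp}

Throughout this section, $\mathbf P=(P_1,\dots,P_k)$ is a list in~$\mathcal P_D$ with~$\pn{P_i}\le1$. If~$V$ and~$V+W$ belong to~$\mathcal V$, then~\eqref{diff} and Taylor's formula give
\begin{equation}
  \label{taylor}
  \begin{aligned}
    K_n^{V+W}[\mathbf P]={}&\sum_{j<m}\frac{(-1)^j}{j!}K_n^V[\mathbf P,W^{(j)}]\\
    &+(-1)^m\int_0^1\frac{(1-u)^{m-1}}{(m-1)!}K_n^{V+uW}[\mathbf P,W^{(m)}]\,du.
  \end{aligned}
\end{equation}

\subsection{A chain of deformations}
Let~$b\ge4$ be an integer. Call~$V\in\mathcal V$ \emph{$b$-regular} if, for every~$\mathbf P$ and every integer~$\ell\ge k$, there is a polynomial~$p_\ell$ in one variable such that
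\begin{equation}
  \label{regular}
  \deg p_\ell\le b\ell,\qquad
  \Big|\frac{K_n^V[\mathbf P]}{k!}-p_\ell(n^{-2})\Big|\le e^{-\ell}\quad\text{for all }n\ge(b\ell)^3.
\end{equation}
The maps in~\eqref{wick} have at most~$Dk/2$ edges, and hence genus at most~$Dk$. So~$V_0$ is $2D$-regular.

Fix an integer~$b_1\ge3$ with~$e^{b_1-1}\ge4C_*$. We claim that if~$V$ is $b$-regular, $V+W\in\mathcal V$, and~$\pn W\le(2eC_*)^{-1}$, then~$V+W$ is $b(1+b_1)$-regular.

Given~$\ell\ge k$, use~\eqref{taylor} with~$m=b_1\ell$, and let~$n\ge(b(\ell+m))^3$. By Lemma~\ref{lem_main}, the integral term divided by~$k!$ is at most
\[
  \binom{k+m}{k}C_*^{k+m}\pn W^m\le(2C_*)^\ell e^{-m}\le\tfrac12e^{-\ell}.
\]
To each term of the sum apply the $b$-regularity of~$V$, with~$\ell+m$ in place of~$\ell$. This gives a polynomial of degree at most~$b(\ell+m)=b(1+b_1)\ell$. After division by~$k!$, the total error is at most
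\[
  \sum_{j<m}\binom{k+j}{k}\pn W^j\,e^{-\ell-m}\le2^{\ell+1}e^{-\ell-m}\le\tfrac12e^{-\ell}.
\]
The claim follows.

Every~$V\in\mathcal V$ is reached from~$V_0$ along a segment in a bounded number of such steps. Hence all potentials in~$\mathcal V$ are $b$-regular with one constant~$b$.

\subsection{From polynomial approximation to the expansion}
Markov's inequality states that a polynomial~$p$ of degree at most~$m$ satisfies $\sup_I|p'|\le2m^2|I|^{-1}\sup_I|p|$ on any interval~$I$. Let~$\nu\ge4m^2$ be an integer, and suppose that~$|p(n^{-2})|\le1$ for all integers~$n\ge\nu$. Each point of~$I=[0,\nu^{-2}]$ lies within~$\nu^{-3}$ of one of the points~$n^{-2}$. Therefore~$\sup_I|p|\le1+2m^2\nu^{-1}\sup_I|p|$, so that~$\sup_I|p|\le2$, and
\begin{equation}
  \label{markov}
  \sup_I\Big|\frac{d^gp}{dx^g}\Big|\le2(2m^2\nu^2)^g,\qquad g\ge0.
\end{equation}

With~$p_\ell$ from~\eqref{regular}, put~$u_k=p_k$ and~$u_\ell=p_\ell-p_{\ell-1}$ for~$\ell>k$. At the points~$n^{-2}$ with~$n\ge(b\ell)^3$ we have~$|u_\ell|\le\varepsilon_\ell$. Here~$\varepsilon_k=2C_*^k$ by Lemma~\ref{lem_main}, and~$\varepsilon_\ell=4e^{-\ell}$ for~$\ell>k$. By~\eqref{markov} with~$m=b\ell$ and~$\nu=(b\ell)^3$,
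\begin{equation}
  \label{ul}
  \Big|\frac{d^gu_\ell}{dx^g}(x)\Big|\le C_g\,\ell^{8g}\varepsilon_\ell,\qquad 0\le x\le(b\ell)^{-6}.
\end{equation}
We can thus define
\begin{equation}
  \label{Fg}
  F_g^V[\mathbf P]=\frac{k!}{g!}\sum_{\ell\ge k}\frac{d^gu_\ell}{dx^g}(0),\qquad\text{and then}\qquad
  |F_g^V[\mathbf P]|\le C_g\,k^{8g}C_*^k\,k!.
\end{equation}

For large~$n$, let~$\ell_n=\lfloor n^{1/3}/b\rfloor$. By~\eqref{regular},
\[
  \frac{K_n^V[\mathbf P]}{k!}=\sum_{\ell=k}^{\ell_n}u_\ell(n^{-2})+O(e^{-\ell_n}).
\]
Expand each~$u_\ell$ at zero up to order~$G-1$. The point~$n^{-2}$ lies in the interval of~\eqref{ul}, so the Taylor remainders add up to at most~$C_{G,k}n^{-2G}$. The terms with~$\ell>\ell_n$ in~\eqref{Fg} are smaller than any power of~$1/n$. This proves~(i), uniformly in~$V\in\mathcal V$. The coefficients of an asymptotic expansion are unique, so the~$F_g^V$ do not depend on the choices made, and they extend to multilinear forms.

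\subsection{Analyticity and the free energy}
The expansion in~(i) is uniform on~$\mathcal V$. Hence the~$F_g^V$ are continuous in~$V$, and we may compare the coefficients of~$n^{-2g}$ in~\eqref{taylor}. So~\eqref{taylor} holds with~$F_g$ in place of~$K_n$. By~\eqref{Fg}, both the term of index~$m$ in the series and the integral remainder are at most
\[
  C_g\,(k+m)^{8g}\,C_*^{k+m}\,\frac{(k+m)!}{m!}\,\pn W^m.
\]
This proves~(ii) with~$r=1/C_*$. Part~(iii) follows by integrating the identity
\[
  \frac d{dt}\log Z_n^{V_t}=-n^2K_n^{V_t}[V-V_0]
\]
over~$[0,1]$ and using~(i).

\section{Proof of Theorem~\ref{th_clt}}
\label{sec_clt}

In this section the constants may also depend on~$P$ and~$f$, and~$n$ is large. Regard~$S=\Tr f(P(X))$ as a function on~$\mathcal M$. The components of its gradient are linear combinations of terms~$a(X)f'(P(X))b(X)$, where~$a$ and~$b$ are monomials. Thus~$\|\nabla S(X)\|$ is bounded by a power of~$2+\|X\|$. On bounded sets, the functional calculus of~$f'$ is Lipschitz in the Hilbert--Schmidt norm. So the equivariant functional~$\eta=\nabla S(\hat X)$ satisfies~$[\eta]_8\le C$. By Lemma~\ref{lem_lin}, $\xi=\mathcal J\eta$ satisfies~$[\xi]_8\le C$ as well.

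Let~$\mathsf P_t$ be the semigroup of~\eqref{sde}. By reversibility, for any~$C^1$ function~$\Phi$ whose gradient grows at most polynomially,
\[
  \Cov(\Phi,S)=\frac1n\int_0^\infty\E\langle\nabla\mathsf P_t\Phi(X),\nabla S(X)\rangle\,dt.
\]
Differentiating the flow with respect to its initial point and using stationarity, we obtain the Helffer--Sj\"ostrand formula
\begin{equation}
  \label{cov}
  \Cov(\Phi,S)=\frac1n\,\E\langle\nabla\Phi(X),\zeta\rangle,
\end{equation}
where~$\zeta$ is the stationary solution of~$\dot\zeta+H(X_t)\zeta=\nabla S(X_t)$. Set
\[
  \Gamma=\frac1n\langle\nabla S(X),\zeta\rangle,\qquad \hat\Gamma=\frac1n\langle\eta,\xi\rangle.
\]

The difference~$\zeta-\xi$ is the stationary solution of the same equation with the source
\[
  \nabla S(X)-\eta+\big(H(\hat X)-H(X)\big)\xi.
\]
This source vanishes when~$\|X\|\le R$. By~\eqref{apriori}, H\"older's inequality, and convexity, $\big\|\,|\zeta-\xi|\,\big\|_4$ is exponentially small in~$n$. The same is then true of~$\|\Gamma-\hat\Gamma\|_2$.

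Next, for~$\|h\|_{L^2}\le1$,
\[
  |\partial_h\hat\Gamma|\le Cn^{-1/2}\big(L(\eta)\|\xi\|+\|\eta\|L(\xi)\big).
\]
The noise has variance~$2/n$, so the Gaussian Poincar\'e inequality gives
\[
  \Var\hat\Gamma\le\frac2n\cdot\frac Cn\,[\eta]_4^2[\xi]_4^2\le\frac C{n^2}.
\]
Hence~$\Var\Gamma\le Cn^{-2}$.

Put~$\sigma_n^2=\Var S$, suppose that~$\sigma_n>0$, and let~$\bar S=(S-\E S)/\sigma_n$. By~\eqref{cov}, $\E\Gamma=\sigma_n^2$. For a continuous function~$\chi:\mathbb R\to[0,1]$, Stein's equation $u'(x)-xu(x)=\chi(x)-\E\chi(\mathcal N)$ has a~$C^1$ solution with~$|u'|\le2$ (see~\cite[Section~3.3]{NP}). Formula~\eqref{cov} with~$\Phi=u(\bar S)$ gives
\[
  \E\chi(\bar S)-\E\chi(\mathcal N)=\E\big[u'(\bar S)(1-\Gamma/\sigma_n^2)\big].
\]
Taking the supremum over~$\chi$, we find that
\begin{equation}
  \label{final}
  d_{\mathrm{TV}}(\bar S,\mathcal N)\le\frac{2\sqrt{\Var\Gamma}}{\sigma_n^2}\le\frac C{n\sigma_n^2}.
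\end{equation}

It remains to consider the mean and the variance. If~$f$ is a polynomial, then Theorem~\ref{th_exp}(i), applied to~$Q=f(P)$, gives
\begin{equation}
  \label{meanvar}
  \E S=nF_0^V[Q]+O(n^{-1}),\qquad \sigma_n^2=F_0^V[Q,Q]+O(n^{-2}).
\end{equation}
For a general~$f$, choose a polynomial~$f_\varepsilon$ with~$|f'-f_\varepsilon'|\le\varepsilon$ on an interval that contains the spectrum of~$P(X)$ whenever~$\|X\|\le R$. Formula~\eqref{cov} implies the Poincar\'e inequality~$\Var S\le(cn)^{-1}\E|\nabla S|^2$. Applied to~$f-f_\varepsilon$ and combined with~\eqref{apriori}, it gives
\[
  \limsup_{n\to\infty}\Var\Tr(f-f_\varepsilon)(P(X))\le C\varepsilon^2.
\]
Therefore~$\sigma_n$ converges to a limit~$\sigma$. If~$\sigma>0$, then~\eqref{final} yields~\eqref{eq_clt}.

Finally, for polynomial~$f$, \eqref{meanvar} shows that the Gaussian laws with parameters~$(\E S,\sigma_n^2)$ and~$(nF_0^V[Q],\sigma^2)$ are within~$O(1/n)$ of each other in total variation. This gives the last assertion, with~$\varkappa=F_0^V[Q]$, and completes the proof.

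\end{document}
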